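\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\FF}{\mathbb F}\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\CH}{\mathrm{CH}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
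\newcommand{\Db}{\mathrm D^b}\newcommand{\RG}{\mathrm R\Gamma}\newcommand{\Nm}{\mathrm N}
\newcommand{\re}{\operatorname{Re}}

\title{Chern characters of periodic braids and Brou\'e's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a periodic braid $\beta$ we construct an exceptional collection of sheaves on the flag variety that is invariant under conjugation by $\beta$. It computes the pairing of the categorical Chern character of $\beta$ with its dual. By twisting the Chern functor with Frobenius we prove the disjointness conjecture for the cohomology of the corresponding Deligne--Lusztig varieties, and Brou\'e's abelian defect group conjecture for principal blocks of groups of Lie type in odd non-defining characteristic. With known reductions, this gives Brou\'e's conjecture for the principal $\ell$-blocks of all finite groups when $\ell\ge13$.
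\end{abstract}
\maketitle

\section{Introduction}

In \cite{OR} Oblomkov and Rozansky constructed a Chern functor
\[\CH\colon \mathrm{MF}^{\mathrm{st}}\to \mathrm D^{\mathrm{per}}(\mathrm{Hilb}_n(\CC^2))\]
on a monoidal category of matrix factorizations that contains the braid group. Their categorified Riemann--Roch formula recovers the triply graded homology of the closure of $\beta$ from $\CH(\beta)$, and the full twist acts on Chern characters by a line bundle. The present paper is about Chern characters of roots of powers of the full twist. In type $A$ these include the braids that close up to torus links.

We use the constructible counterpart of $\CH$, which exists for every reductive group and can be twisted by an endomorphism. Let $G$ be a connected reductive group over $\overline\FF_p$, let $F$ be a bijective endomorphism of $G$, and let $k=\FF_\ell$, $\ell\neq p$. The functor $\CH_F$ sends an equivariant complex of $k$-sheaves on pairs of flags to a complex on the quotient $G/_FG$ of $G$ by twisted conjugation.

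Let $T$ be an $F$-stable maximal torus with Weyl group $W$. We assume that $F$ acts on $V=X_*(T)\otimes\RR$ as $q\phi$, with $q>0$ and $\phi$ of finite order. Suppose that $v\in V\otimes\CC$ satisfies $\phi v=e^{i\theta}v$, $\theta\ge0$, and that no root vanishes on $\re v$. The path
\[\beta(t)=e^{it}v,\qquad 0\le t\le\theta,\]
is a positive braid, which we call \emph{periodic}. For $\theta=2\pi/d$ it is an $F$-twisted $d$-th root of the full twist. It has a standard kernel $\Delta_\beta$ on the basic affine space and a costandard kernel $\nabla_\beta$ on the flag variety. Twisted conjugation by $\beta$ is an autoequivalence $\Psi_\beta$ of the category $\cC$ of complexes on the flag variety that are constructible along Schubert cells.

\begin{theorem}[Theorems~\ref{thm:inv} and \ref{thm:pair}]\label{thm:A}
For a periodic braid $\beta$:
\begin{itemize}
\item the category $\cC$ has a full exceptional collection $E_u$, $u\in W$, such that $\Psi_\beta(E_{F(u)})$ is a shift of $E_u$,
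\item the cohomology of $\RG_c\big(G/_FG,\ \CH_F(\Delta_\beta)\otimes\CH_F(\nabla_\beta)\big)$ lies in one degree and has dimension $|W^F|$.
\end{itemize}
\end{theorem}

If $F$ is conjugation by a lift of $w\in W$, then $G/_FG\cong G/G$ and $\CH_F$ is the untwisted Chern functor. For example, for the torus link $T(n,m)$ the dimension above is $e!\,(n/e)^e$, $e=\gcd(n,m)$.

The main applications come from Steinberg endomorphisms $F$, those for which a power of $F$ is a Frobenius map. Then $G/_FG=\mathrm{pt}/G^F$, and the two Chern characters are the cohomology complexes of the Deligne--Lusztig varieties $Y_\beta$ and $X_\beta=Y_\beta/T^F$.

\begin{theorem}[Section~\ref{sec:disj}]\label{thm:B}
Let $F$ be a Steinberg endomorphism, $\beta$ a periodic braid, and $T'$ the prime-to-$\ell$ part of $T^F$. The complex $C=\RG_c(Y_\beta/T',\ZZ_\ell)$ satisfies
\[\Hom_{\Db(\ZZ_\ell G^F)}(C,C[i])=0,\qquad i\ne0.\]
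In particular, the representations $H^i_c(X_\beta,\overline\QQ_\ell)$ of $G^F$ for different $i$ have no common irreducible constituent.
\end{theorem}

Brou\'e \cite{Br} conjectured that if a finite group $\Gamma$ has an abelian Sylow $\ell$-subgroup $D$, then the principal blocks of $\Gamma$ and of the normalizer $\Nm_\Gamma(D)$ are derived equivalent. For $\Gamma=G^F$ he predicted that the equivalence comes from a Deligne--Lusztig variety. We deduce this from a parabolic version of theorem~\ref{thm:A}.

\begin{theorem}[Section~\ref{sec:proofC}]\label{thm:C}
Let $G$ be a simple algebraic group with a Steinberg endomorphism $F$, and let $\ell\ne p$ be odd. If a Sylow $\ell$-subgroup $D$ of $G^F$ is abelian, then the principal blocks of $\ZZ_\ell G^F$ and $\ZZ_\ell\Nm_{G^F}(D)$ are derived equivalent. The equivalence is given by the cohomology complex of a Deligne--Lusztig variety.
\end{theorem}

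The equivalence is compatible with automorphisms. So it can be combined with the reduction theorem of Marcus, the classification of finite simple groups, and the known cases recalled in section~\ref{sec:proofD}.

\begin{theorem}[Section~\ref{sec:proofD}]\label{thm:D}
Let $\Gamma$ be any finite group with an abelian Sylow $\ell$-subgroup $D$. If $\ell\ge13$, then the principal blocks of $\overline\FF_\ell\Gamma$ and $\overline\FF_\ell\Nm_\Gamma(D)$ are derived equivalent. The same holds for $\ell=5,7,11$, provided no composition factor of $\Gamma$ of order divisible by $\ell^2$ is a sporadic group or the Tits group.
\end{theorem}

The disjointness in theorem~\ref{thm:B} was conjectured by Brou\'e, Malle and Michel \cite{BMa,BMi}. It was known for Coxeter elements \cite{Lu76}, for the half twist and in many cases of rank two \cite{DMR}, and for the full twist and $\mathrm{GL}_n$ \cite{Du,BDuR}. Theorem~\ref{thm:C} was known when the variety is finite \cite{Pu} and in the Coxeter case \cite{BR,DR}. Derived equivalences had been constructed by other methods for $\mathrm{GL}_n(q)$ \cite{ChR}, for unitary groups at linear primes \cite{DVV}, and for various small groups and small primes, see \cite{CrR}. For the sheaves on the Hilbert scheme attached to torus links we refer to \cite{BHM}.

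We do not treat non-principal blocks. We also do not prove that our equivalences are splendid, or describe endomorphism algebras as cyclotomic Hecke algebras. No comparison of $\CH_F$ with the matrix factorization functor is used or claimed.

Several ingredients come from earlier work. The view of representations of $G^F$ as a twisted categorical center or trace is developed in \cite{Lu15,Et}, and semiorthogonal decompositions are applied to traces of Hecke categories in \cite{LNY}. The intertwining functors and the varieties attached to sequences of parabolic subgroups are as in \cite{De97,BBM,DM14,BDaR}. Mutating an exceptional collection as critical values move is the point of view of \cite{Dub}, and proposition~\ref{prop:collide} is a categorical analogue of the vanishing of Stokes entries in \cite{CDG}. Section~\ref{sec:blocks} adapts arguments of Puig and Rickard \cite{Pu,Ri96}. The new ingredient is the family of decompositions in theorem~\ref{thm:flat}.

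Section~\ref{sec:mut} collects facts on mutations and fundamental groups. In section~\ref{sec:braid} we define the categories and the braid action. In section~\ref{sec:inv} we construct the invariant decompositions. Section~\ref{sec:chern} contains the Riemann--Roch formula and the proofs of theorems~\ref{thm:A} and \ref{thm:B}. Theorems~\ref{thm:C} and \ref{thm:D} are proved in section~\ref{sec:blocks}.

\section{Mutations}\label{sec:mut}

\subsection{General facts about exceptional collections}\label{sec:exc}
Let $\cC$ be a $k$-linear triangulated category in which the total spaces $\Hom^\bullet$ are finite-dimensional. Angle brackets denote the generated triangulated subcategory. We write $\cB^\perp$ for the subcategory of objects $\cF$ with $\Hom^\bullet(\cB,\cF)=0$, and ${}^\perp\cB$ for the one with $\Hom^\bullet(\cF,\cB)=0$. Two subcategories are \emph{orthogonal} if there are no morphisms in either direction.

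A collection $E_1,\dots,E_n$ is \emph{exceptional} if $\Hom^\bullet(E_i,E_i)=k$ and $\Hom^\bullet(E_j,E_i)=0$ for $j>i$. It is \emph{full} if it generates $\cC$. In that case there is a dual full exceptional collection $E_n^\vee,\dots,E_1^\vee$, with $\Hom^\bullet(E_i,E_j^\vee)=\delta_{ij}k$. Every object $\cF$ is an iterated extension of the objects $\Hom^\bullet(\cF,E_i^\vee)^*\otimes E_i$, see \cite{Bo}.

\subsection{Configurations of points}\label{sec:conf}

\begin{defn}
Let $\cI$ be a finite set. A point $z\in\CC^\cI$ is \emph{separated} if $\re z_o=\re z_{o'}$ implies $z_o=z_{o'}$. For such $z$, a \emph{$z$-decomposition} of $\cC$ is a family of subcategories $\cA_o$, $o\in\cI$, each generated by an exceptional collection, that generate $\cC$ and satisfy
\[\Hom^\bullet(\cA_o,\cA_{o'})=0\quad\text{if } o\ne o'\text{ and }\re z_o\ge\re z_{o'}.\]
\end{defn}

Consider a path between separated points along which the set of pairs with $z_o=z_{o'}$ is constant. It transports decompositions by the following rule. Suppose two distinct values exchange the order of their real parts. The categories at the value that passes below are unchanged; let $\cB$ be generated by them. A category $\cA_o$ at the value that passes above is replaced by $\langle\cA_o,\cB\rangle\cap\cB^\perp$ if it ends up on the left, and by $\langle\cA_o,\cB\rangle\cap{}^\perp\cB$ if it ends up on the right.

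This is the action of the braid group by mutations \cite{Bo,BK}, with coinciding points treated as parallel strands. We use its standard properties.
\begin{enumerate}
\item[(M1)] Transport depends only on the homotopy class of the path, commutes with equivalences, and preserves the length of an exceptional collection generating $\cA_o$.
\item[(M2)] An exchange of orthogonal categories changes neither of them.
\item[(M3)] Suppose the points move inside small disjoint moving discs, whose projections to $\RR$ are disjoint at both ends of the path. Then the categories generated by the points of each disc are transported along the path of the centers.
\end{enumerate}

\begin{proposition}\label{prop:turn}
Suppose the points labeled by $\cI'\subset\cI$ rotate rigidly counterclockwise inside a vertical strip that contains no other points.
\begin{enumerate}
\item A half turn replaces $\cA_o$, $o\in\cI'$, by $\langle\cA_{<o},\cA_o\rangle\cap\cA_{<o}^\perp$. Here $\cA_{<o}$ is generated by the $\cA_{o'}$, $o'\in\cI'$, with $\re z_{o'}<\re z_o$ at the start.
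\item If a full turn preserves all $\cA_o$, $o\in\cI'$, then these are pairwise orthogonal.
\end{enumerate}
\end{proposition}
\begin{proof}
In a half turn any two distinct values are exchanged once, and the left one passes below. The same braid is obtained by moving the second value over the first, then the third over the first two, and so on. This gives (1).

Split the initial points of $\cI'$ by a vertical line, and let $\cB$, $\cB'$ be generated by the left and the right part. By (1), the first half turn does not change the category generated by the first part, and the second half turn does not change the one generated by the second part. Under the assumption of (2), after a half turn the two parts therefore still generate $\cB$ and $\cB'$, but in the opposite order. Hence $\cB$ and $\cB'$ are orthogonal.
\end{proof}

\subsection{Fundamental groups}\label{sec:pi1}
Take finitely many nonzero linear forms $\alpha$ on a real vector space, and consider the complement of their kernels in the complexification. The points whose real part lies in a given chamber form a convex set, which we treat as one base point. A path $x(t)$ is \emph{minimal positive} if each $\alpha(x(t))$ meets the imaginary axis at most once and crosses it counterclockwise. A chamber $c'$ lies \emph{between} $c$ and $c''$ if no hyperplane separates it from both.

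\begin{proposition}[\cite{De72,Sa}]\label{prop:salvetti}
The minimal positive paths from $c$ to $c'$ form one homotopy class $\gamma_{c',c}$. The fundamental groupoid is presented by these classes and the relations $\gamma_{c'',c'}\gamma_{c',c}=\gamma_{c'',c}$ for $c'$ between $c$ and $c''$. It is generated by the classes with $c,c'$ adjacent.
\end{proposition}

\begin{proposition}\label{prop:slices}
A nonempty Zariski open set $\Omega\subset\CC^r\times\CC^r$ has a real point $(a,b)$ such that $\pi_1(\Omega,(a,b))$ is generated by loops along which one of the two coordinates is constant.
\end{proposition}
\begin{proof}
The second projection $\Omega\to\Omega_2$ onto its image is smooth and has connected fibers. By \cite[Lemma 1.5]{No}, for $b$ in a dense Zariski open set, the fundamental group of the fiber over $b$ surjects onto the kernel of $\pi_1(\Omega)\to\pi_1(\Omega_2)$. Real points are Zariski dense, so there is a real $(a,b)\in\Omega$ with such a $b$. The slice with first coordinate $a$ projects isomorphically onto a dense Zariski open subset of $\Omega_2$. Hence its fundamental group surjects onto $\pi_1(\Omega_2)$.
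\end{proof}

\section{Sheaves on flag varieties}\label{sec:braid}

\subsection{Main categories}
Sheaves are \'etale sheaves of $k$-vector spaces, and Tate twists are trivialized. We use the six operations on quotient stacks \cite{LO}, and write $\DD$ for Verdier duality.

Fix an $F$-stable Levi subgroup $L\subset G$ and an $F$-stable maximal torus and Borel subgroup $T\subset B_L\subset L$. Theorems~\ref{thm:A} and \ref{thm:B} concern the case $L=T$. We keep the assumption $F=q\phi$ on $V$, which holds for every Steinberg endomorphism. Fix an inner product on $V$ invariant under $W$ and $\phi$, and extend it to a complex \emph{bilinear} form on $V\otimes\CC$.

For $a\in V$ let $P_a\supset T$ be the parabolic subgroup with roots $\{\alpha:\alpha(a)\ge0\}$. Then $F(P_a)=P_{\phi a}$. Let $V_L\subset V$ be the common kernel of the roots of $L$. The other roots cut $V_L$ into chambers, which $a\mapsto P_a$ identifies with the parabolic subgroups having Levi factor $L$. The letters $P,Q$ will denote such subgroups. Let $U_P$ and $U_L$ be the unipotent radicals of $P$ and $B_L$, and put $N_P=U_LU_P$.

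\begin{defn}
For the unipotent radical $N$ of a Borel subgroup containing $T$, put
\[\cX(N,Q)=N\backslash G/Q=G\backslash(G/N\times G/Q),\qquad \cC(N,Q)=\Db_c(\cX(N,Q)).\]
We abbreviate $\cC(N_P,Q)$ to $\cC(P,Q)$.
\end{defn}

The $T$-fixed points of $G/Q$ are labeled by $u\in W/W_L$, and their orbits $O_u=N\cdot u$ are affine spaces. We write $u'\le u$ if $O_{u'}\subset\overline{O_u}$. Let $\Delta_u$ and $\nabla_u$ be the $!$- and $*$-extensions of the constant sheaf on $O_u$. Each of these families, suitably ordered, is a full exceptional collection in $\cC(N,Q)$. We have $\Hom^\bullet(\Delta_{u'},\Delta_u)=0$ unless $u'\le u$.

Let $\cI=W_L\backslash W/W_L$. To $o=W_LuW_L$ we attach a bilinear form on $V_L\otimes\CC$ and a subcategory of $\cC(P,Q)$:
\[z_o(a,b)=-(a,ub),\qquad \cA^{\mathrm{std}}_o=\langle\Delta_{u}: u\in o/W_L\rangle.\]

\begin{proposition}\label{prop:order}
Let $a,b\in V_L$ lie in the chambers $P,Q$, and let $u'\le u$ belong to different double cosets $o',o$. Then $z_{o'}(a,b)<z_o(a,b)$. In particular, $\cA^{\mathrm{std}}$ is a $z(a,b)$-decomposition of $\cC(P,Q)$.
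\end{proposition}
\begin{proof}
The Bruhat order is generated by the relations $u'<s_\alpha u'$, where $\alpha$ is a root of $N_P$ with $\alpha(u'b)>0$. Such a step increases $-(a,u'b)$ by $\alpha(u'b)(a,\alpha^\vee)$. This is positive unless $\alpha$ is a root of $L$, in which case the double coset does not change.
\end{proof}

\subsection{Intertwining functors}
The correspondence
\[\cX(N,Q)\xleftarrow{\ \pi\ }(N\cap N')\backslash G/(Q\cap Q')\xrightarrow{\ \pi'\ }\cX(N',Q')\]
defines a functor $R=\pi'_!\pi^*\colon\cC(N,Q)\to\cC(N',Q')$. We mark objects of the target by a prime. The order $\le$ always refers to the source.

\begin{proposition}\label{prop:R}
\begin{enumerate}
\item The functors $R$ compose along triples $(N,Q)$, $(N',Q')$, $(N'',Q'')$ in which $N'$ lies between $N,N''$ and $Q'$ lies between $Q,Q''$.
\item Suppose $N=N'$ or $Q=Q'$. The stalk of $R\cF$ at $u'$ is a shift of $\RG_c(\Omega_{u'},\cF)$, where $\Omega_{u'}=u'Q'Q/Q$ in the first case and $\Omega_{u'}=N'u'Q/Q$ in the second. The stalk of $R\Delta_u$ at $u'$ vanishes unless $u'\le u$, and it is one-dimensional for $u'=u$.
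\item Every $R$ is an equivalence.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $K,K',K''$ be either of the two triples in (1). Every root subgroup of $K'$ lies in $K$ or in $K''$, and $K\cap K''\subset K'$. Hence $K'=(K'\cap K)(K'\cap K'')$ and
\begin{equation}\label{eq:compose}
G/(K\cap K')\times_{G/K'}G/(K'\cap K'')=G/(K\cap K'').
\end{equation}
Base change gives (1). Note that \eqref{eq:compose} also holds for the unipotent radicals of $Q,Q',Q''$.

The formula for stalks is base change, since the fibers of $\pi'$ and of the orbit maps of these unipotent groups are affine spaces. Let $Q^-$ be opposite to $Q$. The conjugate $K$ of $U_{Q^-}$ by $u'$ acts simply transitively on the big cell $\Omega^+_{u'}$ centered at $u'$, and a cocharacter of $T$ contracts this cell to $u'$. Both $\Omega_{u'}$ and $O_{u'}$ are orbits of subgroups of $K$ that are products of root subgroups. So $\Omega_{u'}\cap O_{u'}$ is an affine space. If the $T$-stable set $\Omega_{u'}\cap O_u$ is nonempty, its closure contains $u'$, so $u'\le u$. This proves (2).

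For (3), first let $N'=N$ and $Q'=Q^-$, so that $\Omega_{u'}=\Omega^+_{u'}$. The contraction principle for $\mathbb G_m$-equivariant sheaves (see \cite{Rz}) identifies $\RG_c(\Omega_{u'}^+,\nabla_u)$ with the costalk of $\nabla_u$ at $u'$. Therefore $R\nabla_u$ is a shift of $\Delta'_u$. The same holds if $Q'=Q$ and $N'$ is opposite to $N$, because then $\Omega^+_{u'}\cong(N\cap K)\times\Omega_{u'}$ and $\nabla_u$ is $N$-equivariant.

In both cases the right adjoint $R^\vee=\pi_*\pi'^!$ is conjugate by $\DD$ to the intertwining functor in the reverse direction. So $R^\vee R\nabla_u$ is a shift of $\nabla_u$. The unit $\nabla_u\to R^\vee R\nabla_u$ is nonzero and $\nabla_u$ is exceptional, so the unit is an isomorphism. Thus $R$ is fully faithful, and its image contains the generators $\Delta'_u$.

By (1), any $R$ that changes one of the two groups is a first factor of one such equivalence and a last factor of another. Hence it is an equivalence. A general $R$ is a composite of two of these.
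\end{proof}

\subsection{Braid realization}
Let $\cM$ be the set of pairs $(a,b)\in(V_L\otimes\CC)^2$ such that no root outside $L$ vanishes on $a$ or on $b$. The chambers of this arrangement are the pairs $(P,Q)$. By propositions~\ref{prop:salvetti} and \ref{prop:R}, a path $\gamma$ in $\cM$ from $(P,Q)$ to $(P',Q')$ defines, up to isomorphism, an equivalence
\[\rho(\gamma)\colon\cC(P,Q)\to\cC(P',Q').\]
It depends only on the homotopy class, respects composition, and equals $R$ for a minimal positive path.

The endomorphism $F$ induces universal homeomorphisms of the homogeneous spaces involved, and $F(N_P)=N_{F(P)}$. So $F^*\colon\cC(F(P),F(Q))\to\cC(P,Q)$ is an equivalence, and
\begin{equation}\label{eq:F}
F^*\Delta_{F(u)}\cong\Delta_u,\qquad F^*\rho(\phi\gamma)\cong\rho(\gamma)F^*,\qquad z_{F(o)}(\phi x)=z_o(x).
\end{equation}
Here $\phi$ acts on both coordinates of $x\in\cM$.

\section{Invariant decompositions}\label{sec:inv}

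\subsection{The construction: motivation}
This subsection is not used in the proofs. The linear function $-(a,\cdot)$ on the complex adjoint orbit of $b$ has critical values $z_o(a,b)$, see \cite{GGS}. One expects its thimbles to give a decomposition of $\cC(P,Q)$, which for real $a,b$ is the one by Schubert cells. Rotating $a$ and $b$ in opposite directions does not move the critical values, and on the category it is conjugation by a braid. So the decomposition at $(v,\bar v)$ should be invariant under $\Psi_\beta$.

We define the decompositions by mutation instead. The issue is independence of the path, and proposition~\ref{prop:slices} reduces it to paths along which $a$ or $b$ stays real.

\subsection{The construction: details}
Let $\cM^\circ\subset\cM$ be the Zariski open set on which distinct forms $z_o$ take distinct values. Call $x\in\cM^\circ$ \emph{generic} if $\re x$ lies in a chamber $(P,Q)$ and $z(x)$ is separated. A \emph{decomposition at $x$} is then a $z(x)$-decomposition of $\cC(P,Q)$. All real points of $\cM^\circ$ are generic.

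A path $\gamma$ in $\cM^\circ$ between generic points transports decompositions: we mutate along $z(\gamma)$ and apply $\rho(\gamma)$. By (M1) this is an action of the fundamental groupoid.

\begin{theorem}\label{thm:flat}
There is a unique family of decompositions $\cA(x)$ at the generic points of $\cM^\circ$ that is preserved by transport along all paths and equals $\cA^{\mathrm{std}}$ at all real points.
\end{theorem}
\begin{proof}
We first show that a path between real points with one coordinate constant transports $\cA^{\mathrm{std}}$ to $\cA^{\mathrm{std}}$.

Fix a real $a$. The slice $\{b:(a,b)\in\cM^\circ\}$, if nonempty, is the complement of a complexified real arrangement. By proposition~\ref{prop:salvetti} it is enough to treat a small half circle
\[b(t)=b_0+\epsilon e^{it}b_1,\qquad 0\le t\le\pi,\]
where $b_0$ is a real point on exactly one hyperplane of this arrangement and $b_1$ is a real normal vector. Put $Q=P_{b(0)}$ and $Q'=P_{b(\pi)}$. The functor $\rho$ of this path is $R\colon\cC(P_a,Q)\to\cC(P_a,Q')$, which is the identity if $Q=Q'$.

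Since $z_o(a,b(t))=z_o(a,b_0)+\epsilon e^{it}z_o(a,b_1)$, each group of labels with the same real number $z_o(a,b_0)$ makes a rigid half turn in its own vertical strip. In the notation of proposition~\ref{prop:turn}, mutation replaces $\cA_o=\cA_o^{\mathrm{std}}$ by $\langle\cA_{<o},\cA_o\rangle\cap\cA_{<o}^\perp$. Let $\cA'_o$ and $\cA'_{<o}$ be the standard subcategories of $\cC(P_a,Q')$ with the same labels as $\cA_o$ and $\cA_{<o}$.

Suppose $R\Delta_u$ has a nonzero stalk at $u'$. Then $u'\le u$. Moreover $u'b_0=ub_0$, because $Q,Q'\subset P_{b_0}$ and $u'Q'Q/Q$ meets $O_u$. So the double cosets of $u'$ and $u$ are in the same group. By proposition~\ref{prop:order}, either they are equal or the first starts to the left of the second. The stalk of $R\Delta_u$ at $u$ is one-dimensional, so $R\Delta_u$ is an iterated extension of one shift of $\Delta'_u$ and of shifts of $\Delta'_{u'}$ for such $u'<u$. Induction on the Bruhat order gives
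\[R\cA_{<o}=\cA'_{<o},\qquad R\langle\cA_{<o},\cA_o\rangle=\langle\cA'_{<o},\cA'_o\rangle.\]
The half turn reverses the order in the group, so $\Hom^\bullet(\cA'_{<o},\cA'_o)=0$ by proposition~\ref{prop:order}. Hence
\[R\big(\langle\cA_{<o},\cA_o\rangle\cap\cA_{<o}^\perp\big)=\langle\cA'_{<o},\cA'_o\rangle\cap(\cA'_{<o})^\perp=\cA'_o,\]
as required.

If $b$ is fixed and $a$ makes a half circle around $a_0$, from $P$ to $P'$, only one step changes. A nonzero stalk at $u'$ means that $N_{P'}u'$ meets $N_Pu$. Since $N_P,N_{P'}\subset P_{a_0}$, the fixed points $u'$ and $u$ differ by an element of the stabilizer of $a_0$ in $W$. Thus $(a_0,u'b)=(a_0,ub)$, and the two double cosets are again in the same group.

Now take the real point $(a,b)\in\cM^\circ$ given by proposition~\ref{prop:slices}. The standard decomposition at this point is fixed by a set of generators of $\pi_1(\cM^\circ)$. So it extends uniquely to a family preserved by all paths. For any other real point $(a',b')\in\cM^\circ$, choose a general real $a''$. Consecutive terms of
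\[(a,b),\quad(a'',b),\quad(a'',b'),\quad(a',b')\]
lie in a common slice, so $\cA(a',b')$ is standard.
\end{proof}

By \eqref{eq:F} and uniqueness,
\begin{equation}\label{eq:Fflat}
F^*\cA_{F(o)}(\phi x)=\cA_o(x).
\end{equation}

\subsection{Colliding values}
The point attached to a periodic braid usually lies outside $\cM^\circ$, so we need to understand the family near such points.

\begin{proposition}\label{prop:collide}
Let $x_0\in\cM$ have real part in a chamber, and let $z(x_0)$ be separated. Then the subcategories $\cA_o(x)$ are the same for all generic $x$ close to $x_0$.
\end{proposition}
\begin{proof}
A \emph{cluster} is a maximal set of labels with the same $z_o(x_0)$. Take a ball $\Omega$ around $x_0$ on which $\re x$ stays in one chamber and different clusters stay in disjoint vertical strips. Paths in $\Omega\cap\cM^\circ$ have trivial $\rho$ and only exchange members of one cluster. This set is connected. By (M2), it is enough to find one generic $x\in\Omega$ at which the categories of each cluster are pairwise orthogonal.

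Write $x_0=(a_0,b_0)$, choose $(a_1,b_1)\in\cM^\circ$, and put $x=(a_0+\xi a_1,b_0+\eta b_1)$. Then
\[z_o(x)=z_o(x_0)+\eta\,z_o(a_0,b_1)+\xi\,z_o(a_1,b_0+\eta b_1).\]
Labels with the same first two terms form a \emph{subcluster}. For distinct forms $z_o$ the coefficients of $\xi$ are distinct polynomials in $\eta$. So for $0<\epsilon'\ll\epsilon\ll1$ the torus $|\xi|=\epsilon'$, $|\eta|=\epsilon$ lies in $\Omega\cap\cM^\circ$. Choose a generic point $x$ on it at which the subclusters lie in disjoint vertical strips. By theorem~\ref{thm:flat}, mutation along any loop in the torus preserves $\cA(x)$.

When $\xi$ goes around its circle, each subcluster makes a rigid full turn. By proposition~\ref{prop:turn}(2) its categories are pairwise orthogonal. When $\eta$ goes around, the subclusters move in small discs, whose centers make a rigid full turn in each cluster. By (M3) and proposition~\ref{prop:turn}(2), different subclusters of a cluster are orthogonal too.
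\end{proof}

\subsection{Periodic braids}

\begin{defn}
A \emph{periodic braid for $L$} is a path $\beta(t)=e^{it}v$, $0\le t\le\theta$, where $v\in V_L\otimes\CC$, $\phi v=e^{i\theta}v$, and $\re v$ lies in a chamber $P$. The path $(\beta,\bar\beta)$ in $\cM$ goes from $(P,P)$ to $(F(P),F(P))$, and we set
\[\Psi_\beta=F^*\rho(\beta,\bar\beta)\colon\cC(P,P)\to\cC(P,P).\]
\end{defn}

\begin{theorem}\label{thm:inv}
The category $\cC(P,P)$ has a semiorthogonal decomposition with components $\cA_o$, $o\in\cI$, such that $\cA_o$ is generated by an exceptional collection of length $|o/W_L|$ and
\[\Psi_\beta(\cA_{F(o)})=\cA_o.\]
\end{theorem}
\begin{proof}
The rotations $r_t(a,b)=(e^{it}a,e^{-it}b)$ preserve $\cM$ and all $z_o$. Put $x_0=(v,e^{i\epsilon}\bar v)$, with $\epsilon$ small and such that $z(x_0)$ is separated. Then $\sigma=r_{-\theta}\phi$ fixes $x_0$. Let $\cA_o=\cA_o(x)$ for generic $x$ near $x_0$. The point $\sigma x$ is also generic and near $x_0$, so $\cA_o(\sigma x)=\cA_o$ by proposition~\ref{prop:collide}.

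The path $r_t\sigma x$, $0\le t\le\theta$, ends at $\phi x$ and is close to $(\beta,\bar\beta)$. The values $z_o$ are constant on it, so there are no mutations. Thus $\cA_{F(o)}(\phi x)=\rho(\beta,\bar\beta)\cA_{F(o)}$, and \eqref{eq:Fflat} gives the formula. The lengths are those of the standard decomposition, by (M1).
\end{proof}

\section{Chern functor}\label{sec:chern}

\subsection{Definitions}
Let $\cY_0,\cY_1$ be $G$-varieties, and let $F\colon\cY_0\to\cY_1$ be a morphism with $F(gy)=F(g)F(y)$. For a $G$-equivariant complex $\cK$ on $\cY_0\times\cY_1$ put
\[\CH_F(\cK)=\mathrm{pr}_{G!}\,e^*\cK,\qquad e\colon G\times\cY_0\to\cY_0\times\cY_1,\quad e(g,y)=(y,gF(y)).\]
This complex is equivariant for $g\mapsto hgF(h)^{-1}$, so it lives on $G/_FG$.

Let $\beta$ be a periodic braid for $L$. Cut it into minimal positive paths, with consecutive chambers $P=P_0,P_1,\dots,P_m=F(P)$, and let $U_i=U_{P_i}$. Let
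\[\cZ=\Big\{(y_0,\dots,y_m)\in\prod_i G/U_i:\ (y_i,y_{i+1})\in G\cdot(U_i,U_{i+1})\text{ for all }i\Big\}.\]
By \eqref{eq:compose} this does not depend on the subdivision. The group $L$ acts freely on the right. For a closed subgroup $K\subset L$, the quotient $\cZ/K$ is the analogous variety of chains in $\prod_i G/KU_i$. Let $\pi^K$ be its projection to $G/KU_0\times G/KU_m$. The kernels of $\beta$ are
\[\Delta_\beta=\pi^{U_L}_!k\ \text{ on }G/N_{P_0}\times G/N_{P_m},\qquad \nabla_\beta=\pi^L_*k\ \text{ on }G/P_0\times G/P_m.\]
We want to compute
\[\mathbb H(\beta)=\RG_c\big(G/_FG,\ \CH_F(\Delta_\beta)\otimes\CH_F(\nabla_\beta)\big).\]

\subsection{Riemann--Roch formula}

\begin{proposition}\label{prop:RR}
Let $E_1,\dots,E_n$ be any full exceptional collection in $\cC(P,P)$. Up to an overall shift, $\mathbb H(\beta)$ is an iterated extension of the complexes $\Hom^\bullet(\Psi_\beta E_i,E_i^\vee)^*$.
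\end{proposition}
\begin{proof}
First we find a kernel for $\Psi_\beta$. By base change, $\rho(\beta,1)$ is the $!$-integral transform with kernel $\Delta_\beta$ in the variable $G/N_P$.

The reverse of $\bar\beta$ consists of minimal positive paths through $P_m,\dots,P_0$. Its functor is $\pi_{0!}\pi_m^*$, where $\pi^L=(\pi_0,\pi_m)$. So $\rho(1,\bar\beta)$ is the right adjoint $\pi_{m*}\pi_0^!$. The map $\pi_0$ is smooth and $G/P_m$ is proper. By $G$-equivariance, $\pi^L$ is locally over $G/P_0$ the product of the identity with a fixed map. The K\"unneth formula therefore gives $\pi^L_*\pi_0^*\cF\cong\mathrm{pr}_0^*\cF\otimes\nabla_\beta$. Hence $\rho(1,\bar\beta)$ is a shift of the $!$-integral transform with kernel $\nabla_\beta$. We ignore this shift.

Put $\cY_i=G/N_{P_i}\times G/P_i$ and $\cX=G\backslash\cY_0$. Push $\Delta_\beta\boxtimes\nabla_\beta$ forward with compact supports along
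\begin{equation}\label{eq:push}
G\backslash(\cY_0\times\cY_m)\to G\backslash\cY_0\times G\backslash\cY_m
\end{equation}
and pull it back by $1\times F$. The result is a complex $\cK$ on $\cX\times\cX$ with $\Psi_\beta\cF=\mathrm{pr}_{2!}(\mathrm{pr}_1^*\cF\otimes\cK)$.

Let $j\colon\cX\to\cX\times\cX$ be the diagonal and $\delta=j_!k$. The base change of \eqref{eq:push} along $(1,F)$ is $G\backslash(G\times\cY_0)$, which maps to the source of \eqref{eq:push} by $e$. Pushing forward to $G/_FG$ and using the K\"unneth formula, we get
\[\RG_c(\cX\times\cX,\cK\otimes\delta)=\mathbb H(\beta).\]
On the other hand, for $\cF,\cG\in\cC(P,P)$,
\[\RG_c\big(\cX\times\cX,\cK\otimes(\cF\boxtimes\DD\cG)\big)=\RG_c(\cX,\Psi_\beta\cF\otimes\DD\cG)=\Hom^\bullet(\Psi_\beta\cF,\cG)^*.\]

It remains to show that $\delta$ is an iterated extension of the objects $E_i\boxtimes\DD E_i^\vee$. The category $\Db_c(\cX\times\cX)$ is generated by the $\Delta_u\boxtimes\Delta_{u'}$. By the K\"unneth formula, the objects $E_i\boxtimes\DD E_{i'}^\vee$ form a full exceptional collection in it, with dual collection $E_i^\vee\boxtimes\DD E_{i'}$. Finally,
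\[\Hom^\bullet(\delta,E_i^\vee\boxtimes\DD E_{i'})=H^\bullet\big(\cX,j^!(E_i^\vee\boxtimes\DD E_{i'})\big)=\Hom^\bullet(E_{i'},E_i^\vee),\]
which is $k$ for $i=i'$ and zero otherwise. We conclude by section~\ref{sec:exc}.
\end{proof}

\begin{defn}
A periodic braid for $L$ is of \emph{Sylow type} if, for every $w\in W_L$, the number $e^{i\theta}$ is not an eigenvalue of $w\phi$ on $V_L^\perp\otimes\CC$. This is automatic for $L=T$.
\end{defn}

\begin{theorem}\label{thm:pair}
If $\beta$ is of Sylow type, then
\[\dim H^\bullet(\mathbb H(\beta))\le|(\Nm_G(L)/L)^F|.\]
If $L=T$, then equality holds and the cohomology lies in one degree.
\end{theorem}
\begin{proof}
Apply proposition~\ref{prop:RR} to the concatenation of exceptional collections in the components $\cA_o$ of theorem~\ref{thm:inv}. If $E_i\in\cA_o$ and $F(o)\ne o$, then $\Psi_\beta E_i$ lies in the subcategory generated by the other members of the collection. So $E_i$ contributes zero.

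Suppose $o=W_LuW_L$ is $F$-stable. Then $w\phi u\phi^{-1}=uw'$ for some $w,w'\in W_L$, and so $w\phi(uv)=e^{i\theta}uv$. Since $\beta$ is of Sylow type, $uv\in V_L\otimes\CC$. The stabilizer of $v$ in $W$ is $W_L$, so $W_L\subset uW_Lu^{-1}$. Thus the $F$-stable double cosets are the elements of $(\Nm_W(W_L)/W_L)^F=(\Nm_G(L)/L)^F$. For each of them $|o/W_L|=1$, and $\cA_o$ is generated by one exceptional object $E_o$. Then $\Psi_\beta E_o\cong E_o[n_o]$, and the contribution is one-dimensional. This proves the inequality.

For $L=T$ we have to show that all $n_o$ are equal. Let $r$ be the order of $\phi$. Then $\Psi_\beta^rE_u\cong E_u[m_u]$ for all $u\in W$, and $m_u=rn_u$ for $u\in W^F$. The finite-dimensional graded space $\Hom^\bullet(E_u,E_{u'})$ is isomorphic to its shift by $m_{u'}-m_u$, so it vanishes unless $m_u=m_{u'}$. If the $m_u$ were not all equal, $\cC(P,P)$ would be an orthogonal sum of two nonzero subcategories. This is impossible: the $\Delta_u$ are indecomposable generators, and $\Hom^\bullet(\Delta_u,\Delta_{us})\ne0$ for every simple reflection $s$ with $u<us$.
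\end{proof}

Theorems~\ref{thm:inv} and \ref{thm:pair} for $L=T$ give theorem~\ref{thm:A}.

\subsection{Proof of theorem~\ref{thm:B}}\label{sec:disj}
From now on $F$ is a Steinberg endomorphism and $\Gamma=G^F$. For a periodic braid for $L$ put
\[Y_\beta=\{y\in\cZ:y_m=F(y_0)\},\qquad X_\beta=Y_\beta/L^F.\]
These varieties are smooth and of pure dimension. The group $L^F$ acts freely on $Y_\beta$, and the stabilizers in $\Gamma$ of points of $Y_\beta$ are $p$-groups.

By Lang's theorem $G/_FG=\mathrm{pt}/\Gamma$, and for $K=U_L$ or $L$ the locus $y_m=F(y_0)$ in $\cZ/K$ is $Y_\beta/K^F$. Proper base change gives $\CH_F(\Delta_\beta)=\RG_c(Y_\beta/U_L^F,k)$. For $\nabla_\beta$ the map $e$ is smooth and $\mathrm{pr}_G$ is proper, so $\CH_F(\nabla_\beta)=\RG(X_\beta,k)$. On $\mathrm{pt}/\Gamma$ the functor $\RG_c$ takes derived coinvariants. By Poincar\'e duality for $X_\beta$, up to a shift,
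\begin{equation}\label{eq:DL}
\mathbb H(\beta)^*\cong\mathrm R\Hom_{k\Gamma}\big(\RG_c(Y_\beta/U_L^F,k),\ \RG_c(X_\beta,k)\big).
\end{equation}

Suppose now that $L^F=D\times L'$, where $D$ is an abelian $\ell$-group and $|L'|$ is prime to $\ell$. Put
\[A=\ZZ_\ell D,\qquad C=\RG_c(Y_\beta/L',\ZZ_\ell).\]
We identify bimodules with modules over the product group. By \cite{Ri94}, $C$ is represented by a bounded complex of finitely generated $\ZZ_\ell[\Gamma\times D]$-modules that are projective over $\ZZ_\ell\Gamma$ and over $A$. Then
\[\cE=\Hom^\bullet_{\ZZ_\ell\Gamma}(C,C)\]
is a complex of $A$-bimodules, free on each side, which computes the morphisms $C\to C[i]$ in $\Db(\ZZ_\ell\Gamma)$. Tensor products with $\cE$ are taken for the action on the target.

\begin{corollary}\label{cor:bound}
The complex $\cE\otimes_Ak$ is a direct summand of a shift of $\mathbb H(\beta)^*$.
\end{corollary}
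\begin{proof}
We have $C\otimes_Ak\cong\RG_c(X_\beta,k)$. Since $U_L^F\subset L'$, the complex $C\otimes_{\ZZ_\ell}k$ is a summand of $\RG_c(Y_\beta/U_L^F,k)$. Now use \eqref{eq:DL}.
\end{proof}

Take $L=T$. By theorem~\ref{thm:pair}, $\cE\otimes_Ak$ has cohomology in at most one degree. The ring $A$ is local, so $\cE$ is homotopy equivalent to a free $A$-module placed in that degree. The identity of $C$ shows that this degree is $0$. Finally, $H_c^\bullet(X_\beta,\overline\QQ_\ell)$ is a summand of $C\otimes\overline\QQ_\ell$, so it has no endomorphisms of nonzero degree. This proves theorem~\ref{thm:B}.

\section{Principal blocks}\label{sec:blocks}

\subsection{Sylow subgroups}
Assume the hypotheses of theorem~\ref{thm:C}, with $D\ne1$, and put $H=\Nm_\Gamma(D)$.

For a root of unity $\zeta$, let $f\in\ZZ[x]$ be the minimal polynomial of $q\zeta$. A \emph{Sylow torus} for $\zeta$ is an $F$-stable torus $\mathbf S\subset G$ that is maximal with the property that $f(F)=0$ on $X_*(\mathbf S)$. We use the following fact from \cite[Theorem 3.2]{EM}. Since $\ell$ is odd and $D$ is abelian, there are a $\zeta$ with $\ell\mid f(1)$ and a Sylow torus $\mathbf S$ for $\zeta$ such that $D$ lies in the connected center of $L=\mathrm C_G(\mathbf S)$. In particular $L^F=D\times L'$, with $|L'|$ prime to $\ell$.

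\begin{proposition}\label{prop:local}
We have $\mathrm C_G^\circ(D)=L$, $\mathrm C_\Gamma(D)=L^F$ and $H=\Nm_\Gamma(L)$.
\end{proposition}
\begin{proof}
This is well known, and we recall the argument. Let $K$ be the quotient of the reductive group $\mathrm C_G^\circ(D)$ by its connected center, and let $\tilde K$ be its simply connected cover. The group $\tilde K^F$ has order $|K^F|$ and is generated by $p$-elements \cite{St}. A central Sylow $\ell$-subgroup of a finite group is a direct factor, so it is trivial if the group is generated by $p$-elements. We apply this to the image of $\tilde K^F$ in $K^F$, and then to $\tilde K^F$. It follows that $\ell\nmid|K^F|$.

As $\ell\mid f(1)$, the image of $\mathbf S$ in $K$ must be trivial. Hence $\mathrm C_G^\circ(D)=L$, and so $H=\Nm_\Gamma(L)$. Finally, $\mathrm C_G(D)/\mathrm C_G^\circ(D)$ is an $\ell$-group \cite[Proposition 13.16]{CE}, while $L^F$ contains a Sylow $\ell$-subgroup of $\Gamma$. So $\mathrm C_\Gamma(D)=L^F$.
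\end{proof}

Thus $W_\zeta=H/L^F=(\Nm_G(L)/L)^F$ has order prime to $\ell$ and acts faithfully on $D$. The principal block of $\ZZ_\ell H$ is $\ZZ_\ell\bar H$, where $\bar H=H/L'\cong D\rtimes W_\zeta$.

Replacing $\zeta$ by its conjugate, write $\zeta=e^{i\theta}$ with $0\le\theta\le\pi$. Choose $F$-stable $T\subset B_L\subset L$, and let $V_\zeta$ be the $\zeta$-eigenspace of $\phi$. The Galois conjugates of $V_\zeta$ span $X_*(\mathbf S)\otimes\CC$, so the roots vanishing on $V_\zeta$ are exactly those of $L$. Call $v\in V_\zeta$ \emph{admissible} if $\re v$ lies in a chamber $P$ of $V_L$. A general $v$ is admissible and defines a periodic braid $\beta$. It is of Sylow type, since otherwise some $F$-stable maximal torus of $L$ would contain a torus contradicting the maximality of $\mathbf S$.

Because $\theta\le\pi$, the path $\beta$ is minimal positive, and $Y_\beta$ is the usual Deligne--Lusztig variety
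\[Y_P=\{gU_P:\ g^{-1}F(g)\in U_PF(U_P)\}.\]
We keep the notation $A,C,\cE$ of section~\ref{sec:disj}. The bounded derived categories of finitely generated modules used below have the Krull--Schmidt property.

\subsection{Properties of the complex}

\begin{proposition}\label{prop:indep}
The isomorphism class of $C$ in $\Db(\ZZ_\ell[\Gamma\times D])$ does not depend on the admissible vector $v$. It is invariant under every bijective endomorphism $\alpha$ of $G$ that commutes with $F$ and preserves $D$.
\end{proposition}
\begin{proof}
If $\theta=0$, then $Y_P=\Gamma/U_P^F$. The first claim is then the independence of the Harish-Chandra bimodule from the parabolic subgroup \cite{HL}.

Let $\theta>0$. Suppose $v$ and $e^{it}v$ are admissible, with chambers $P,P'$ and $0<t<\theta$. Describe $Y_P$ by the subdivision $P,P',F(P)$, and $Y_{P'}$ by $P',F(P),F(P')$. The cyclic shift
\[(y,y',F(y))\mapsto(y',F(y),F(y'))\]
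is $\Gamma\times L^F$-equivariant. It is a universal homeomorphism, because $F$ is one. So $v$ and $e^{it}v$ give isomorphic complexes.

Now take any $v_0\in V_\zeta$ on which no root outside $L$ vanishes, and choose $t\in(0,\theta)$ with $e^{it}v_0$ admissible. Every admissible $v$ near $v_0$ gives the same complex as $e^{it}v$, hence as $e^{it}v_0$. The set of these $v_0$ is connected and the admissible vectors are dense in it. The first claim follows.

By proposition~\ref{prop:local}, $\alpha$ preserves $L$. It therefore acts on $V_L$, permutes the chambers, and preserves $V_\zeta$. So $\alpha(P)$ is the chamber of the admissible vector $\alpha v$. The map $\alpha\colon Y_P\to Y_{\alpha(P)}$ is a universal homeomorphism that intertwines the actions of $\Gamma\times L^F$ through $\alpha$. This gives the second claim.
\end{proof}

For $u\in W_\zeta$, let $A_u$ be the bimodule $A$ with one of the two actions twisted by $u$. These bimodules are indecomposable and pairwise non-isomorphic.

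\begin{proposition}\label{prop:End}
\begin{enumerate}
\item The action map $A\to\cE$ is a split monomorphism of complexes of bimodules.
\item There is an isomorphism $\cE\cong\bigoplus_{u\in W_\zeta}A_u$ in $\Db(\ZZ_\ell[D\times D])$.
\item The complex $C$ is indecomposable in $\Db(\ZZ_\ell[\Gamma\times D])$.
\end{enumerate}
\end{proposition}
\begin{proof}
The $\ZZ_\ell$-linear trace of an endomorphism of a projective $\ZZ_\ell\Gamma$-module is divisible by $|\Gamma|$. So the supertrace defines a map of complexes of bimodules
\[\tau\colon\cE\to A,\qquad \tau(g)=|\Gamma|^{-1}\sum_{d\in D}\mathrm{str}(gd^{-1})\,d.\]
The terms of $C$ are free over $A$, so $\mathrm{str}(d)=0$ for $d\ne1$. The degree formula for Lusztig induction \cite{DM} gives the Euler characteristic $\chi(X_\beta)=\pm|\Gamma:L^F|_{p'}$. Hence $\tau(\mathrm{id})=|D|\chi(X_\beta)/|\Gamma|$ is a unit of $\ZZ_\ell$, which proves (1).

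Apply proposition~\ref{prop:indep} to conjugation by a lift of $u$ to $H$. This automorphism is inner on $\Gamma$, so $C$ is isomorphic to its twist by $u$ on the factor $D$ alone. Consequently $\cE$ is isomorphic to its one-sided twist by $u$, and by (1) every $A_u$ is a summand of $\cE$. By Krull--Schmidt,
\[\cE\cong\cE'\oplus\bigoplus_{u\in W_\zeta}A_u.\]
Corollary~\ref{cor:bound} and theorem~\ref{thm:pair} give $\dim H^\bullet(\cE\otimes_Ak)\le|W_\zeta|$. Thus $\cE'\otimes^{\mathrm L}_Ak=0$, and $\cE'=0$ by Nakayama's lemma. This proves (2).

Suppose $C=C_1\oplus C_2$. By (2), for one of the two summands the algebra $B=\End_{\Db(\ZZ_\ell\Gamma)}(C_i)$ is a sum of bimodules $A_u$ with $u\ne1$. An element of $A_u$ that commutes with $D$ is killed by all $d-u(d)$. For $u\neq1$ it is therefore not a unit of $A$, and lies in $\mathfrak mA_u$, where $\mathfrak m$ is the maximal ideal of $A$. So $1\in\mathfrak mB$. Then $B=\mathfrak mB$, hence $B=0$ and $C_i=0$.
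\end{proof}

The variety $\{g\in G:g^{-1}F(g)\in F(U_P)\}$ is a torsor over $Y_P$ for $U_P\cap F(U_P)$, and a torsor over the affine space $F(U_P)$ for $\Gamma$. It follows that $\ZZ_\ell\otimes^{\mathrm L}_{\ZZ_\ell\Gamma}C$ is the trivial $D$-module $\ZZ_\ell$, placed in one degree $n$. Put
\[h(-)=H^n(\ZZ_\ell\otimes^{\mathrm L}_{\ZZ_\ell\Gamma}-).\]

\begin{proposition}\label{prop:extend}
Let a finite group $J$ of order prime to $\ell$ act on $\Gamma$, preserving $D$ and the isomorphism class of $C$. Then $C$ extends to a complex $\hat C$ of modules over $(\Gamma\times D)\rtimes J$ such that $J$ acts trivially on $h(\hat C)$.
\end{proposition}
\begin{proof}
Let $C^+$ be the complex induced from $C$. It restricts to a sum of $|J|$ copies of $C$, and $h(C^+)$ is the regular representation $\ZZ_\ell J$. For $g\in J$, an isomorphism between $C$ and its twist by $g$ defines an endomorphism of $C^+$ that sends $1\in\ZZ_\ell J$ to a unit multiple of $g$. So the homomorphism $\End(C^+)\to\End_J(\ZZ_\ell J)$ of finite $\ZZ_\ell$-algebras is surjective.

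Lift the projector onto the invariants to an idempotent of $\End(C^+)$, and let $\hat C$ be its image. By proposition~\ref{prop:End}(3), $\hat C$ restricts to a sum of copies of $C$. There is exactly one copy, since $h(\hat C)$ has rank one.
\end{proof}

\subsection{Proof of theorem~\ref{thm:C}}\label{sec:proofC}
Write $H=D\rtimes J$ by the Schur--Zassenhaus theorem; then $L'\subset J$. The diagonal embedding of $J$ identifies $(\Gamma\times D)\rtimes J$ with $\Gamma\times H$. By propositions~\ref{prop:indep} and \ref{prop:extend}, $C$ extends to a complex $\hat C$ for $\Gamma\times H$ with trivial action on $h(\hat C)$. We show that every such extension gives an equivalence of principal blocks.

The complex $\hat C$ is indecomposable and $h(\hat C)$ is the trivial module. So it belongs to the principal block $B_0$ of $\ZZ_\ell\Gamma$ and to the principal block $\ZZ_\ell\bar H$ of $\ZZ_\ell H$. It is perfect on each side, because $|H:D|$ is prime to $\ell$.

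The action of $\bar H$ gives an algebra homomorphism
\[\eta\colon\ZZ_\ell\bar H=\bigoplus_{u\in W_\zeta}A\dot u\to H^0(\cE),\]
where $\dot u\in\bar H$ lifts $u$. Since $\eta(\dot u)$ is invertible, proposition~\ref{prop:End}(1) shows that $\eta|_{A\dot u}$ has a left inverse $\tau_u$ as a map of bimodules. The matrix $(\tau_u\eta|_{A\dot u'})$ has identity maps on the diagonal. Its other entries are maps between non-isomorphic indecomposable bimodules, so it is invertible. Thus $\eta$ is a split monomorphism. By proposition~\ref{prop:End}(2) it is an isomorphism, and $\cE$ has no other cohomology. Hence
\[\hat C\otimes^{\mathrm L}_{\ZZ_\ell\bar H}-\colon\Db(\ZZ_\ell\bar H)\to\Db(B_0)\]
is fully faithful.

Both algebras are symmetric, so the left and the right adjoint of this functor are both given by the dual complex. The left and right orthogonals of the image therefore coincide, and $\Db(B_0)$ is the orthogonal sum of the image and its complement. Decomposing the module $B_0$ accordingly gives a central idempotent of $B_0$. Since $B_0$ is a block, the complement is zero. This proves theorem~\ref{thm:C}.

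\subsection{Proof of theorem~\ref{thm:D}}\label{sec:proofD}
In this subsection $\ell\ge5$, and the coefficients are extended to $\overline\FF_\ell$.

\begin{defn}
A non-abelian finite simple group $S$ with an abelian Sylow $\ell$-subgroup $D$ is \emph{good} if the following holds whenever $S\subset\tilde S\subset\mathrm{Aut}(S)$ and $\ell\nmid|\tilde S:S|$. There is a complex of modules over
\[\Sigma=\{(g,g')\in\tilde S\times\Nm_{\tilde S}(D):\ gS=g'S\}\]
whose restriction to $S\times\Nm_S(D)$ gives a derived equivalence of the principal blocks, and whose induction to $\tilde S\times\Nm_{\tilde S}(D)$ matches the principal blocks of these two groups.
\end{defn}

If $\tilde S/S$ is abelian, the last condition can always be achieved by twisting with one of its characters. We use the following known results.
\begin{enumerate}
\item[(R1)] Let a finite group have abelian Sylow $\ell$-subgroups, and let all its non-abelian composition factors of order divisible by $\ell$ be good. Then Brou\'e's conjecture holds for its principal block. This is the reduction theorem of Marcus \cite{Ma96}, based on \cite{FH}; see also \cite{CrR}.
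\item[(R2)] The group $S$ is good if $D$ is cyclic and $\mathrm{Out}(S)$ is abelian \cite{Ro,Ma96}, if $S$ is alternating of degree at least $7$ \cite{ChR,Ma04}, and if $S=\mathrm{PSL}_2(\ell^r)$ \cite{Ok,Ma03}.
\end{enumerate}

\begin{proposition}\label{prop:good}
Let $S=G^F/Z$ be a non-abelian simple group, where $G$ is simple and simply connected in characteristic $p\ne\ell$ and $Z$ is the center of $G^F$. If the Sylow $\ell$-subgroups of $S$ are abelian and nontrivial, then $S$ is good.
\end{proposition}
\begin{proof}
Suppose $\ell$ divides $|Z|$. Then $G^F$ is $\mathrm{SL}_r$ or $\mathrm{SU}_r$ with $\ell\mid r$. It contains the permutation matrix of the cycle $(1\,2\dots\ell)$ and the matrix $\mathrm{diag}(\omega,\omega^{-1},1,\dots,1)$, where $\omega$ has order $\ell$. These generate an $\ell$-group and their commutator is not scalar, contrary to the assumption. So $\ell\nmid|Z|$, the Sylow subgroups of $\Gamma=G^F$ and $S$ can be identified, and $Z$ acts trivially on the principal block.

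Write $\Nm_{\tilde S}(D)=D\rtimes J$, so that $\Sigma=(S\times D)\rtimes J$. Every automorphism of $S$ lifts uniquely to $\Gamma$, and the lift is the restriction of a bijective endomorphism of $G$ commuting with $F$ \cite[Section 2.5]{GLS}. By propositions~\ref{prop:indep} and \ref{prop:extend}, $C$ extends to a complex $\hat C$ of $\Sigma$-modules with trivial action on $h(\hat C)$. Its restriction gives an equivalence by section~\ref{sec:proofC}. The derived $\tilde S$-coinvariants of its induction are a shift of the trivial module $h(\hat C)$, so the principal blocks correspond.
\end{proof}

Let $S$ be a non-abelian composition factor, of order divisible by $\ell$, of a group as in theorem~\ref{thm:D}. Its Sylow $\ell$-subgroups are abelian. We go through the classification of finite simple groups.

If $S$ is of Lie type in a characteristic other than $\ell$, it is good by proposition~\ref{prop:good}. This includes $A_5=\mathrm{PSL}_2(4)$ and $A_6=\mathrm{PSL}_2(9)$. In characteristic $\ell$ only the groups $\mathrm{PSL}_2(\ell^r)$ have abelian Sylow $\ell$-subgroups. These and the other alternating groups are good by (R2). So are the sporadic groups and the Tits group when $\ell^2\nmid|S|$, since their outer automorphism groups have order at most two.

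For $\ell\ge13$, the only one of these last groups with $\ell^2\mid|S|$ is the Monster, for $\ell=13$. Its Sylow $13$-subgroup is not abelian, so it does not occur. Thus every such $S$ is good, and (R1) proves theorem~\ref{thm:D}.

\end{document}
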